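\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\renewcommand{\d}{\partial}
\newcommand{\md}{\mathrm d}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\tx}{t_{\mathrm{ex}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\title[Kerr-de Sitter spacetimes at the Nariai limit]{Kerr-de Sitter spacetimes at the Nariai limit: the final states of all small perturbations}
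\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the final states of all small vacuum perturbations, without symmetry, of the Nariai spacetime, the unstable limit of the Kerr-de Sitter family in which the event and cosmological horizons merge. Every observer sees convergence to de Sitter space, or sees exponential convergence to a Kerr-de Sitter or rotating Nariai metric, or falls into a black hole and has a finite lifetime. It follows that slowly rotating Kerr-de Sitter black holes are non-linearly stable uniformly up to this end of the subextremal range, and that arbitrarily small perturbations of the Nariai spacetime can produce arbitrarily many black holes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Nariai spacetime is the product of two-dimensional de Sitter space with a round sphere,
\[
 g_N=-\md T^2+\cosh^2(T)\,\md X^2+g_{S^2}.
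\]
It solves Einstein's equation $\Ric(g)=\Lambda g$ with $\Lambda=1$, a normalization that we keep throughout. It is the limit of the region between the horizons of a Schwarzschild-de Sitter black hole as the mass increases to its largest value \cite{GP83}, so it lies on the boundary of the subextremal Kerr-de Sitter family. It is also the standard exception to the cosmic no-hair conjecture, since it is geodesically complete and its spheres never expand.

Homogeneous perturbations of $g_N$ make the spheres either expand forever or collapse, see \cite{B09}. For general perturbations, the picture going back to Ginsparg and Perry \cite{GP83} and to Bousso \cite{Bo98} is that some parts of space expand, others collapse, and exteriors of nearly maximal black holes form in between. The evidence for this has been perturbative or semiclassical, see also \cite{MTY21}, or numerical and restricted to Gowdy symmetry \cite{B09,BEF17}. In this paper we prove a classification of this kind for all small perturbations of the Nariai initial data.

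Inside the subextremal range much is known. Petersen and Vasy \cite{PV21}, extending \cite{V13}, reduced the decay of linear waves on every subextremal Kerr-de Sitter spacetime to mode stability, which Hintz \cite{H26} has since proved for scalar waves. Non-linear stability was proved for slow rotation by Hintz and Vasy \cite{HV18}, see also Fang \cite{F21}, and in the full subextremal range, assuming mode stability for Einstein's equation, by Hintz, Petersen and Vasy \cite{HPV25}. The expanding region is treated in \cite{FS24,HV24}. All of these results fix a subextremal black hole, and none controls the size of the admissible perturbations as the horizons merge. At the limit itself, Tapia del Moral \cite{T26} recently constructed special spherically symmetric solutions with a scalar field which become extremal Schwarzschild-de Sitter.

There are two obstacles at the Nariai limit. The first is a growing mode which is not pure gauge. Because of it, the solution follows a non-stationary metric for an arbitrarily long time and may then leave every small neighborhood of $g_N$. The second is trapping. Decay estimates lose derivatives, so they cannot simply be perturbed from $g_N$, while resolvent estimates are not available on a non-stationary background.

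We deal with these as follows. The Killing vector field singled out in \cite{PV21} allows us to extend the Kerr-de Sitter family smoothly across the Nariai limit, to a five-parameter family which contains the growing mode. We then prove a high frequency estimate for \emph{every} small time-dependent perturbation of $g_N$, with no assumption that it converges. For this we commute the equation with an operator whose symbol vanishes on the unstable manifold of the trapped set. Such commutations were used on stationary backgrounds by Dyatlov \cite{D16}, Holzegel and Kauffman \cite{HK20} and Mavrogiannis \cite{M21}, and on asymptotically stationary ones by Hintz \cite{H21}. The low frequencies are then handled by explicit computations on $g_N$ alone. We remove the non-decaying modes with the finite-dimensional changes of parameters and gauge introduced in \cite{HV18}, which we apply repeatedly as time proceeds. The way the two estimates are combined is modeled on the perturbation theory of Keller and Liverani \cite{KL99}. No Nash-Moser iteration, constraint damping or earlier black hole stability theorem is needed.

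\subsection{Kerr-de Sitter spacetimes near the Nariai limit}

Fix $X_0\in\R$. Near the line $X=X_0$ we use coordinates $(t,y)$ defined by
\begin{equation}\label{eq: patch}
 e^t=\sinh T+\cosh T\cos(X-X_0),\qquad y=\cosh T\sin(X-X_0).
\end{equation}
With $x=e^{-t}y$ we have $g_N=-\md t^2+e^{2t}\md x^2+g_{S^2}$. Translations of $t$ at fixed $y$, and of $x$ at fixed $t$, are isometries. The past of the line $y=0$ is $\{|y|<1\}$, and we work in the larger region
\[
 U:=[0,\infty)_t\times[-10,10]_y\times S^2_\omega.
\]
It lies in $\{T\geq0\}$, its sides are spacelike, and it is the future domain of dependence of $U\cap\{t=0\}$. An orthonormal frame of the first factor is
\[
 D_0:=\d_t+y\d_y,\qquad D_1:=\d_y,\qquad D_1D_0=(D_0+1)D_1.
\]

The horizons of the Kerr-de Sitter spacetime with parameters $(m,a)$ lie at the roots of
\[
 \mu(r)=(r^2+a^2)\Big(1-\frac{r^2}3\Big)-2mr.
\]
For $(m,a)=(\frac13,0)$ this is $-\frac13r(r-1)^2(r+2)$. For small $a,B\in\R$ there is therefore a unique $(m,r_0)$ near $(\frac13,1)$ with $\mu'(r_0)=0$ and $\mu(r_0)=B^2$. Near $r_0$ we may write
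\[
 \mu(r)=B^2-\rho(r)^2,\qquad \rho(r_0)=0,\quad \rho'>0,
\]
with everything analytic in $(r,a^2,B^2)$. The spacetime is subextremal precisely when $B\neq0$, and its event and cosmological horizons are then at $\rho=\mp|B|$. Put $b=1+\frac{a^2}3$ and $c=1+\frac{a^2}3\cos^2\theta$. In the coordinates $(\tau,r,\psi,\theta)$ of \cite{PV21}, which corotate at $r=r_0$, the dual metric $G$ is given by
\begin{equation}\label{eq: KdS}
 (r^2+a^2\cos^2\theta)G=\mu\,\d_r^2-\mu^{-1}W^2+G_{\mathrm{ang}},
\end{equation}
where
\begin{align*}
 W&=b\Big((r^2+a^2)\d_\tau+a\frac{r_0^2-r^2}{r_0^2+a^2}\d_\psi\Big),\\
 G_{\mathrm{ang}}&=c\,\d_\theta^2+\frac{b^2}{c\sin^2\theta}\Big(a\sin^2\theta\,\d_\tau+\frac{r_0^2+a^2\cos^2\theta}{r_0^2+a^2}\d_\psi\Big)^2.
\end{align*}

We transplant this to $U$. Let $\beta=(A,B,J)\in\R\times\R\times\R^3$, let $a=|J|$, and let $(\theta,\psi)$ be polar coordinates on $S^2$ with axis $J$. Set
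\[
 \Phi:=Ae^t+By,\qquad \Xi:=BD_0-\Phi D_1.
\]
Where $\Phi,B,J$ are small, define a function $r$ by $\rho(r)=\Phi$, and vector fields
\[
 \d_\tau:=\frac{\rho'(r_0)}{b(r_0^2+a^2)}\,\Xi,\qquad V_0:=\rho'(r)D_0,\qquad V_1:=\rho'(r)D_1+\frac{\rho'(r)\Xi-W}{\rho(r)}.
\]
The coefficients of $\Xi$ and $a\d_\psi$ in the last numerator vanish at $r=r_0$, so the quotient is smooth. We define $g_\beta$ through its dual metric,
\[
 (r^2+a^2\cos^2\theta)G_\beta:=-V_0^2+V_1^2+G_{\mathrm{ang}}.
\]

\begin{lemma}\label{le: family}
The components of $g_\beta$ with respect to $D_0$, $D_1$ and $TS^2$ are smooth functions of $(\Phi,B,J,\omega)$, and $g_0=g_N$. Moreover $\Ric(g_\beta)=g_\beta$, and $g_\beta$ is locally isometric to \eqref{eq: KdS} wherever $\Phi^2\neq B^2$.
\end{lemma}

\begin{proof}
The function $a\cos\theta$ and the rotation field $R_J:=a\d_\psi$ are linear in $J$. Since $c=b-\frac{a^2}3\sin^2\theta$, the tensor $G_{\mathrm{ang}}-c\,g_{S^2}^{-1}$ is a quadratic form in $\d_\tau$ and $R_J$ with smooth coefficients, and it vanishes for $J=0$. This gives the first assertion.

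We have $D_0\Phi=\Phi$, $D_1\Phi=B$, $\Xi\Phi=0$ and $[\Xi,D_0]=[\Xi,D_1]=0$. Where $\mu\neq0$, the field $\d_r:=(BV_1-\Phi V_0)/\mu$ therefore satisfies $\d_rr=1$ and commutes with $\d_\tau,\d_\psi,\d_\theta$. As $BV_0-\Phi V_1=W$, we get $-V_0^2+V_1^2=\mu\d_r^2-\mu^{-1}W^2$. These four fields are thus coordinate fields in which $G_\beta$ takes the form \eqref{eq: KdS}. Einstein's equation extends to the remaining points and parameters by continuity.
\end{proof}

For $A=0$ the metric $g_\beta$ is stationary and defined on all of $U$. If $B\neq0$, it is the subextremal Kerr-de Sitter exterior $\{|y|<1\}$, extended analytically across both future horizons. If $B=0$, it is the rotating Nariai metric \cite{BM99}. The parameter $A$ describes the instability.

\subsection{Main result}

\begin{assumption}\label{ass: main}
Let $(\gamma,K)$ be a smooth solution of the vacuum constraint equations with $\Lambda=1$ on $\R_X\times S^2$, such that
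\[
 \|\gamma-(\md X^2+g_{S^2})\|_{C^N}+\|K\|_{C^N}\leq\e.
\]
Let $(M,g)$ be its maximal future globally hyperbolic development.
\end{assumption}

Closed universes $S^1\times S^2$ correspond to periodic data. Our sign convention is $K=\frac12\d_T\gamma$ in Gaussian coordinates. An \emph{observer} is a future inextendible causal curve starting on the initial hypersurface.

\subsubsection{Final states}

\begin{thm}[The final states]\label{thm: final}
For every $d\in\mathbb N$ there are $N\in\mathbb N$ and $\e_*,\alpha,C>0$ such that, under Assumption \ref{ass: main} with $\e\leq\e_*$, every observer is of one of the following types.
\begin{enumerate}[label=(\alph*)]
\item\label{it: dS} \emph{De Sitter.} It eventually stays in a coordinate region $[0,\infty)_t\times\mathbb B$, with $\mathbb B\subset\R^3$ a ball, in which
\[
 g=-\md t^2+e^{2t/\sqrt3}\gamma_\infty+O(e^{-\alpha t}).
\]
Here $\gamma_\infty$ is a Riemannian metric on $\mathbb B$, and the error is measured with $\md t^2+e^{2t/\sqrt3}\gamma_\infty$. If the observer is a geodesic, it is future complete.
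\item\label{it: KdS} \emph{Kerr-de Sitter or Nariai.} It eventually stays in an embedded copy of $U$ in which
\[
 |g-g_{(0,B,J)}|\leq C\e e^{-\alpha t}
\]
for some $|B|+|J|\leq C\e$. The same bound holds for all derivatives of order at most $d$.
\item\label{it: BH} \emph{Collapse.} It passes through a trapped sphere $S$ such that every causal curve in $J^+(S)$ has length at most $C$.
\end{enumerate}
\end{thm}

In particular, every observer with infinite lifetime sees the metric settle down to a de Sitter, Kerr-de Sitter or rotating Nariai metric. No genericity is assumed.

\subsubsection{Stability up to the Nariai limit}

\begin{thm}[Uniform stability]\label{thm: uniform}
For every $d\in\mathbb N$ there are $N\in\mathbb N$ and $\e_*,\alpha,C>0$ with the following property. Let $B_0\neq0$ and $|B_0|+|J_0|\leq\e_*$. Consider smooth vacuum data on $\{t=0,\ |y|\leq11\}$ whose $C^N$ distance from the data of $g_{(0,B_0,J_0)}$ is
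\[
 \e\leq\e_*|B_0|.
\]
Then their development contains a copy of $U$ in which $g-g_{(0,B,J)}$ and its derivatives of order at most $d$ are bounded by $C\e e^{-\alpha t}$, where $B\neq0$ and $|B-B_0|+|J-J_0|\leq C\e$.
\end{thm}

The admissible rotation does not shrink as the horizons merge. The admissible perturbation is proportional to the difference of their radii, which is the optimal order, because the rotating Nariai data lie at distance $O(|B_0|)$. Since $t\approx|B||\tau|$ and both surface gravities are approximately $|B|$, the decay rate is a fixed fraction of the surface gravity.

\subsubsection{Expansion, collapse and fragmentation}

Consider data as in Assumption \ref{ass: main} which depend on $\lambda>0$ and differ from the Nariai data by $\lambda(\dot\gamma,\dot K)+o(\lambda)$ in $C^N$. Put
\[
 \varphi(X):=\frac1{4\pi}\int_{\{X\}\times S^2}\Big(\frac14\tr_{S^2}\dot\gamma+\frac12\tr_{S^2}\dot K\Big).
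\]
By Lemma \ref{le: Birkhoff} below, $\varphi=\varphi_0+\varphi_1\cos X+\varphi_2\sin X$ with constants $\varphi_j$.

\begin{thm}[Which final states occur]\label{thm: criterion}
Let $\lambda$ be sufficiently small. If $\varphi>0$, every observer is of type \ref{it: dS}. If $\varphi<0$, every observer is of type \ref{it: BH}. If $\varphi$ changes sign, all three types occur, and every observer which is not of type \ref{it: dS} or \ref{it: BH} is of type \ref{it: KdS} with a subextremal limit,
\[
 |B|=\lambda\sqrt{\varphi_1^2+\varphi_2^2-\varphi_0^2}+o(\lambda).
\]
\end{thm}

At first order there are thus at most two sign changes on an interval of length $2\pi$. Gravitational waves remove this restriction at second order. The resulting fragmentation is a classical vacuum counterpart of the one that Bousso \cite{Bo98} derived from quantum fluctuations.

\begin{thm}[Fragmentation]\label{thm: fragmentation}
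For all $n\geq2$, $N\in\mathbb N$ and $\e>0$ there are $2\pi$-periodic data as in Assumption \ref{ass: main} with the following property. A later Cauchy hypersurface contains, within one period, $2n$ consecutive disjoint slabs $I_j\times S^2$, and the domain of dependence of each contains a non-contractible sphere $S_j$. All observers meeting $S_j$ are of type \ref{it: dS} if $j$ is even, and of type \ref{it: BH} if $j$ is odd.
\end{thm}

\begin{remark}
We do not describe the future boundary of the collapsing regions. We also do not prove that Nariai limits are absent for a dense set of data. Theorem \ref{thm: criterion} shows this only along directions with $\varphi_0^2\neq\varphi_1^2+\varphi_2^2$.
\end{remark}

Local existence, uniqueness and Cauchy stability for quasilinear wave equations and for Einstein's equation are used freely, see \cite{R09}.

\section{The linearized setup}\label{sec: linear}

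In this section we find all non-decaying solutions of the linearized equation on $(U,g_N)$. Let $\nabla$ be the connection of $g_N$, let $\D$ be the symmetrized covariant derivative on one-forms, and let $\G h=\operatorname{div}h-\frac12\md\tr h$. The linearization of $\Ric(g)-g$ at $g_N$ is
\begin{equation}\label{eq: linearized}
 h\mapsto-\tfrac12Ph+\D\G h,\qquad P:=2-\Delta_L,
\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian. We use $P$ on one-forms as well, and then $\G P=P\G$.

We decompose tensors using the null frame $D_0\pm D_1$, so that they become functions of $(t,y)$ with values in tensors on $S^2$. The fields $D_0,D_1$ act componentwise. Let $\Omega_1,\Omega_2,\Omega_3$ be the Lie derivatives along the rotations. The Casimir operator $\mathcal L=-\sum\Omega_i^2$ has eigenvalues $\ell(\ell+1)$. The frame is parallel along $D_0$, and $\nabla_{D_1}(D_0\pm D_1)=\pm(D_0\pm D_1)$. Hence $\nabla_{D_1}=D_1-\mathbf s$, with $\mathbf s$ a constant diagonal matrix with entries in $\{0,\pm1,\pm2\}$. The operator $\Delta_L$ is the sum of the Lichnerowicz Laplacians of the two factors, which are $D_0^2+D_0-(D_1-\mathbf s)^2+\mathbf s^2$ and $\mathcal L$. Therefore $P=P_0$, where
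\[
 P_j:=-\big(D_0+j+\tfrac12\big)^2+D_1^2-2\mathbf sD_1-\mathcal L+\tfrac94,\qquad D_1P_j=P_{j+1}D_1.
\]

All norms are taken on the slices of constant $t$ in $U$. We write $\|\cdot\|$ for the $L^2$ norm, and
\[
 \|h(t)\|_s:=\|h(t)\|_{H^{s+1}}+\|D_0h(t)\|_{H^s}.
\]
With $D=D_0+j+\frac12$, define the energy density and flux
\begin{align*}
 \mathrm e_j[u]&:=\int_{S^2}|Du|^2+|D_1u|^2+\sum_i|\Omega_iu|^2+|u|^2,\\
 \mathrm f_j[u]&:=y\,\mathrm e_j[u]-2\Re\int_{S^2}\langle D_1u,Du\rangle.
\end{align*}
From $2\Re\langle Dv,v\rangle=\d_t|v|^2+\d_y(y|v|^2)+2j|v|^2$ and $D_1D=(D+1)D_1$ we obtain
\begin{equation}\label{eq: energy}
 \d_t\mathrm e_j+\d_y\mathrm f_j+2j\,\mathrm e_j+2\int_{S^2}|D_1u|^2
 =2\Re\int_{S^2}\big\langle-P_ju-2\mathbf sD_1u+\tfrac{13}4u,\,Du\big\rangle.
\end{equation}
Note that $\sgn(y)\,\mathrm f_j\geq(|y|-1)\mathrm e_j$.

Let $\Q$ be the finite-dimensional space of solutions of $Pv=0$ of the form
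\[
 v=e^tc_0+yc_1+c_2,
\]
where the $c_i$ are independent of $(t,y)$, $c_0$ and $c_1$ have $\ell=0$, and $c_2$ has $\ell\leq1$.

\begin{prop}[Mode expansion]\label{prop: expansion}
Let $h$ be a symmetric $2$-tensor or a one-form on $U$ with $Ph=0$. There is a unique $\Pi h\in\Q$ such that
\[
 |\Pi h|+e^{t/2}\|(h-\Pi h)(t)\|_0\leq C\|h(0)\|_6
\]
for all $t\geq0$. The map $\Pi$ is linear and commutes with $\G$ and with translations of $t$.
\end{prop}

\begin{proof}
For $u=D_1^jh$ the right hand side of \eqref{eq: energy} is at most $8\mathrm e_j$. Hence $\|D_1^jh\|_0=O(e^{-t})$ for $j=5,6$, with constants bounded by $C\|h(0)\|_6$ here and below. The traces $u_j:=D_1^jh|_{y=0}$ thus satisfy $u_5,u_6=O(e^{-t})$ in $L^2(S^2)$, and
\[
 \big(\d_t+j+\tfrac12\big)^2u_j+\big(\mathcal L-\tfrac94\big)u_j=u_{j+2}-2\mathbf su_{j+1}.
\]
The homogeneous solutions have exponents $1-j$ and $-2-j$ for $\ell=0$, and $-j$ and $-1-j$ for $\ell=1$. For $\ell\geq2$ the operator $\mathcal L-\frac94$ is positive, and they are $O(e^{-(j+1/2)t})$ in the energy norm on $S^2$. Solving successively for $j=4,\dots,0$, we find in this norm
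\[
 u_4,u_3,u_2=O(e^{-3t/4}),\quad u_1=c_1+O(e^{-3t/4}),\quad u_0=e^tc_0+c_2+O(e^{-t/2}).
\]
The $c_i$ have the stated values of $\ell$, and the $\ell=0$ part of $c_2$ is $\mathbf sc_1$. The latter says precisely that $e^tc_0+yc_1+c_2\in\ker P$. The estimate now follows from Taylor's formula in $y$, whose remainder is a fivefold integral of $D_1^5h$. The other assertions hold because a tensor $e^tv'+v''$, with $v',v''$ independent of $t$, decays only if it is zero.
\end{proof}

The next lemma is the Nariai case of the linearized Birkhoff theorem, cf.\ \cite{GP83,MTY21}. Let $\Phi[h]$ be the mean of $\frac14\tr_{S^2}h$ over $S^2$. It vanishes when $h=\D w$. Let $\dot g_\beta:=\d_\lambda g_{\lambda\beta}|_{\lambda=0}$. From the definition of $g_\beta$ we read off
\begin{equation}\label{eq: g dot}
 \Phi[\dot g_\beta]=Ae^t+By,\qquad \dot g_{(0,0,J)}=-4e^t\md x\cdot R_J^\flat.
\end{equation}

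\begin{lemma}\label{le: Birkhoff}
If $h$ is annihilated by \eqref{eq: linearized}, then $\Phi[h]$ is locally a linear combination of $\sinh T$, $\cosh T\cos X$ and $\cosh T\sin X$, or equivalently of $e^t$, $y$ and $(1-y^2)e^{-t}$. Every element of $\Q_0:=\Q\cap\ker\G$ is of the form
\[
 v=\dot g_{\dot\beta(v)}+\D w(v),
\]
with $\dot\beta(v)\in\R^5$ and a smooth one-form $w(v)$, both linear in $v$.
\end{lemma}

\begin{proof}
The equation decouples according to $\ell$ and parity. Below, $g_2$ is the metric of the first factor, and $k$, $\mathcal A$, $\phi$ are a symmetric $2$-tensor, a one-form and a function on that factor.

For $\ell=0$ we have $h=k+2\phi g_{S^2}$, with $\phi=\Phi[h]$. Linearizing the Ricci tensor of a warped product gives $\Box\phi=-2\phi$ and $2\nabla^2\phi=\dot\varkappa g_2$, where $\dot\varkappa$ is the variation of the Gauss curvature in the direction $k$. Thus $\nabla^2\phi=-\phi g_2$, which is the first assertion. For $v\in\Q_0$ the third solution cannot occur. After subtracting some $\dot g_{(A,B,0)}$ we therefore have $\phi=0$ and $\dot\varkappa=0$. On a simply connected surface of constant curvature, $\dot\varkappa=0$ implies that $k$ is a Lie derivative of the metric \cite{C61}.

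For $\ell=1$ and odd parity, $h$ is a sum of terms $\mathcal A\cdot R_J^\flat$, and the equation is $\md{*}\md\mathcal A=0$. By \eqref{eq: g dot} we can subtract a multiple of $\dot g_{(0,0,J)}$ to arrange $\mathcal A=\md\phi$. The term is then $\D(\phi R_J^\flat)$.

For $\ell=1$ and even parity, $h$ is a sum of terms $kY+\mathcal A\cdot\md Y+\phi Yg_{S^2}$, where $\nabla^2Y=-Yg_{S^2}$. Adding $\D(\phi\,\md Y)$ removes the last term, and subtracting $\D(\mathcal AY)$, with the new $\mathcal A$, removes the middle one. For $h=kY$, the $S^2$ components of the equation give $\tr k=0$, and the trace-free part of the $g_2$ components then gives $k=0$.

Linearity in $v$ is arranged by choosing a basis of $\Q_0$.
\end{proof}

\section{Normally hyperbolic trapping}\label{sec: trapping}

We now prove that high frequencies decay on every small perturbation of $(U,g_N)$. Let $\d_0,\dots,\d_4$ denote $D_0,D_1,\Omega_1,\Omega_2,\Omega_3$, and let $z=(t,y,\omega)$. We consider equations
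\begin{equation}\label{eq: quasilinear}
 Ph+\sum_{i,k}q^{ik}(z,h)\,\d_i\d_kh=F(z,h,\d h)+f(z)
\end{equation}
on $U\cap\{t\leq t_*\}$, where the $q^{ik}=q^{ki}$ are real scalars, $q^{00}=0$ and $F(z,0,0)=0$. The functions $q,F,f$ are smooth, and $q,F$ obey a fixed $C^{s+3}$ bound near $(h,\d h)=0$. We write $|f(t)|$ for the supremum over the slice of all derivatives of $f$ of order at most $s+2$.

\begin{thm}[High frequency estimate]\label{thm: high}
For every sufficiently large $s$ there are $\de_0,C>0$ and $\alpha\in(0,\frac18]$, independent of $t_*$, with the following property. Let $\de\leq\de_0$, and suppose that $q(\cdot,0)$, $\md_{(h,\d h)}F(\cdot,0,0)$ and $f$ are bounded by $\de$ in $C^{s+2}$. Then every smooth solution of \eqref{eq: quasilinear} with $\sup_t\|h(t)\|_s\leq\de$ satisfies
\[
 e^{4\alpha t}\|h(t)\|_s^2\leq C\|h(0)\|_{s+1}^2+C\int_0^te^{4\alpha t'}\big(\|h(t')\|_0^2+|f(t')|^2\big)\md t'.
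\]
\end{thm}

One derivative is lost, but only on the initial data. The theorem follows from a linear estimate. Let $Q=\sum q^{ik}(z)\d_i\d_k$ be as above, with
\[
 \|q\|_{C^{N_0}}\leq C\de.
\]
We write $\Psi^k_\de$ for $t$-dependent pseudodifferential operators of order $k$ on the slices, with kernels supported in $\{|y|\leq8\}^2$, for which a fixed finite number of seminorms, including $t$-derivatives, are $O(\de)$. The integer $N_0$ is chosen so that this number suffices for the finitely many compositions and Sobolev bounds below. It does not depend on $s$. Fix an even function $\chi\in C_c^\infty((-5,5))$ which is non-increasing in $|y|$ and equal to $1$ for $|y|\leq4$.

\begin{prop}\label{prop: main}
For small $\de$ there is an operator
\[
 Z=D_1-Z_0D_0-iZ_1,
\]
where the $Z_k\in\Psi^k_\de$ have real scalar principal symbols and vanish at $t=0$, with the following property. Put $\|v\|_Z:=\|v\|+\|\chi Zv\|$. For $0\leq j\leq s$ and every smooth $u$ there is a function $\E_j[u](t)$, uniformly comparable to $\|u\|_0^2+\sum_i\|\chi\d_iZu\|^2$, such that
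\begin{equation}\label{eq: main}
 \frac{\md}{\md t}\E_j[u]+C^{-1}\E_j[u]\leq C\big(\|(P_j+Q)u\|_Z^2+\|u\|_Z^2+\|D_1u\|_Z^2\big).
\end{equation}
For $j\geq2$ the last term can be omitted.
\end{prop}

We first show how this implies the theorem. We will use that
\begin{equation}\label{eq: Z commutators}
 [Z,D_0]-D_1,\quad [Z,D_1],\quad [Z,\Omega_i],\quad Z-D_1\quad\in\quad\Psi_\de^0D_0+\Psi_\de^1.
\end{equation}
In particular $\|\d_iu\|_Z^2\leq C\E_j[u]$.

\begin{proof}[Proof of Theorem \ref{thm: high}, assuming Proposition \ref{prop: main}]
Take $s\geq\max(N_0+2,8)$. By the equation, all spacetime derivatives of $h$ of order at most $s+1$ are bounded in $L^2$ by $C(\|h\|_s+|f|)$. Hence $h$ and $\d h$ are $O(\de)$ in $C^{N_0}$, and the proposition applies with $q^{ik}(z,h(z))$.

Let $u$ range over the tensors $u_{I,j}=\Omega^ID_1^jh$, where $\Omega^I$ is a word in the $\Omega_i$ and $|I|+j\leq s$. Differentiating \eqref{eq: quasilinear} gives
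\[
 (P_j+Q)u_{I,j}=\sum\mathbf m\,\d_iu+R.
\]
The sum is finite, the matrices $\mathbf m$ are $O(\de)$ in $C^{N_0}$, and $R$ involves at most $s$ derivatives of $h$. In each product occurring in $R$ or $\d R$, all factors but one can be estimated in $L^\infty$, so
\[
 \|R\|_Z\leq C\|R\|_0\leq C\de\|h\|_s+C|f|.
\]
Since the $Z_k$ are principally scalar, $[Z,\mathbf m]-D_1\mathbf m\in\Psi_\de^{-1}D_0+\Psi^0_\de$, where $D_1\mathbf m$ denotes the differentiated matrix. Also $\|D_0\d_iu\|_{H^{-1}}\leq C(\|h\|_s+|f|)$. It follows that
\[
 \|(P_j+Q)u_{I,j}\|_Z^2\leq C\de^2\sum_{I',j'}\E_{j'}[u_{I',j'}]+C|f|^2.
\]

For $j=0,1$, the tensor $D_1u_{I,j}$ is either $u_{I,j+1}$ or of the form $\Omega_iu_{I',j+1}$. The last term of \eqref{eq: main} is therefore bounded by the energies with index $j+1$. Let $\E$ be the sum of the $\E_j[u_{I,j}]$ with weights $\Gamma^{\min(j,2)}$. For $\Gamma$ large and then $\de$ small, we get
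\[
 \E'+C^{-1}\E\leq C\sum\|u_{I,j}\|_Z^2+C|f|^2.
\]

It remains to estimate the sum. Every term is at most $C\|h\|_{s-1}^2$, except for $\|\chi Zu\|^2$ when $u$ has order $s$. In that case write $u=\d_iu'$ with $i\geq1$, and put $v=\chi Zu'$. Then
\[
 \|\chi Zu\|\leq C\|v\|_{H^1}+C\|h\|_{s-1},\qquad \|v\|\leq C\|h\|_{s-1},\qquad \|v\|_{H^2}^2\leq C\E.
\]
Interpolating first for $v$ and then for $h$, we bound the sum by $\eta\E+C_\eta\|h\|_0^2$ for any $\eta>0$. Hence $\E'+4\alpha\E\leq C(\|h\|_0^2+|f|^2)$ for some $\alpha>0$. Since $\|h\|_s^2\leq C\E$ and $\E(0)\leq C\|h(0)\|_{s+1}^2$, the theorem follows.
\end{proof}

To construct $Z$ we need the unstable manifold of the perturbed flow. Let $i\sigma$ and $i\xi$ be the symbols of $D_0$ and $D_1$, and let $\eta\in T^*S^2$. The principal symbol of $P+Q$ is
\[
 \mathrm p=(\sigma-H_+)(\sigma-H_-),\qquad H_\pm=\pm\sqrt{\xi^2+|\eta|^2}\,\big(1+O(\de)\big).
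\]
For $Q=0$, the trapped set is $\{y=\xi=0\}$ and its unstable manifold is $\{\xi=0\}$.

\begin{lemma}[The unstable manifold]\label{le: unstable}
There are smooth real functions $\zeta_\pm(t,y,\omega,\eta)$, homogeneous of degree one in $\eta\neq0$ and vanishing at $t=0$, such that the Hamilton field of $\mathrm p$ is tangent to
\[
 \Gamma_\pm:=\{\sigma=H_\pm,\ \xi=\zeta_\pm\}.
\]
On $\{|\eta|=1\}$ they are $O(\de)$ in $C^{N_0-1}$, uniformly in $t_*$.
\end{lemma}

\begin{proof}
We drop the subscript $\pm$. Along the flow of $\sigma-H$ we have $\dot t=1$, $\dot y=y-H_\xi$ and $\dot\xi=-\xi+H_y$. Tangency is therefore the quasilinear equation
\[
 \d_t\zeta+(y-H_\xi)\d_y\zeta-H_\eta\d_\omega\zeta+H_\omega\d_\eta\zeta+\zeta=H_y,
\]
with the derivatives of $H$ evaluated at $\xi=\zeta$. On $\{|\eta|=1\}$ it takes the form
\[
 \big(\d_t+y\d_y\mp\mathcal X+\mathcal W(\zeta)+1\big)\zeta=w(\zeta).
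\]
Here $\mathcal X$ generates the geodesic flow of $S^2$. The vector field $\mathcal W$ and the function $w$ depend on the point and on the value of $\zeta$. Up to errors which are $O(\de)$ in $C^{N_0-1}$, we have $w=0$ and $\mathcal W(0)=0$. The characteristics leave through $y=\pm10$, so no boundary condition is needed.

We differentiate with $\d_y$ and with the lifted rotation fields. The latter commute with $\mathcal X$ and span the tangent spaces of $\{|\eta|=1\}\cong SO(3)$, while each $\d_y$ increases the damping coefficient by one. Let $n(t)$ be the $C^{N_0-1}$ norm of $\zeta(t,\cdot)$. Integration along characteristics gives, as long as $n$ is small,
\[
 n(t)\leq C\int_0^te^{-(t-t')}\big(\de+n(t')^2\big)\md t'.
\]
Thus $n\leq C\de$, and the solution exists up to $t_*$. The $t$-derivatives are bounded by the equation.
\end{proof}

Let $\chi_1$ be a cutoff, homogeneous of degree zero, which is supported in $\{|y|\leq7,\ |\xi|\leq|\eta|\}$ and equals $1$ on $\{|y|\leq6,\ 2|\xi|\leq|\eta|\}$. Define symbols $z_k$ of degree $k$ in $(\xi,\eta)$ by the two equations
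\[
 z_0H_\pm+z_1=\chi_1\zeta_\pm,
\]
and let $Z_k\in\Psi_\de^k$ be their quantizations. Then $Z$ has principal symbol $i\mathrm z$, where $\mathrm z=\xi-z_0\sigma-z_1$ equals $\xi-\chi_1\zeta_\pm$ on $\{\sigma=H_\pm\}$. For the rest of the section we abbreviate
\[
 E:=\int\mathrm e_j[u]\,\md y,\qquad E_Z:=\int\chi^2\mathrm e_{j+1}[Zu]\,\md y,\qquad S:=(P_j+Q)u.
\]
The definition of $S$ gives
\begin{equation}\label{eq: H minus one}
 \|D_0\d_iu\|_{H^{-1}}+\|D_0Zu\|_{H^{-1}}\leq C\big(E^{1/2}+\|S\|\big).
\end{equation}

\begin{lemma}[The commutator]\label{le: commutator}
We have
\[
 \|\chi(P_{j+1}+Q)Zu\|\leq C\|S\|_Z+C\de(E+E_Z)^{1/2}.
\]
\end{lemma}

\begin{proof}
The operator $\mathcal C:=(P_{j+1}+Q)Z-Z(P_j+Q)$ vanishes when $Q=0$ and $Z=D_1$. Since $q^{00}=0$, it contains no $D_0^3$. Hence $\chi\mathcal C\in\sum_{k\leq2}\Psi_\de^{2-k}D_0^k$. The principal symbol $\mathrm c$ of $\mathcal C$ is a linear combination of $\{\mathrm p,\mathrm z\}$ and $\sigma\mathrm z$. For $|y|<6$ it thus vanishes on $\Gamma_\pm$, by Lemma \ref{le: unstable}.

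For $|y|<6$, the function $\mathrm z$ is a defining function of $\Gamma_\pm$ in $\{\sigma=H_\pm\}$. On this sheet, $\mathrm c/\mathrm z$ is therefore a symbol of degree one and size $O(\de)$. Choose $a_0\sigma+a_1$ to agree with it on both sheets. Then $\mathrm c-(a_0\sigma+a_1)\mathrm z$ is a quadratic polynomial in $\sigma$ which vanishes at $\sigma=H_\pm$, so it is $\mathrm p$ times a symbol of degree zero and size $O(\de)$. Quantizing, we obtain
\[
 \chi\mathcal C\in\chi\big(\Psi_\de^0D_0+\Psi_\de^1\big)Z+\Psi_\de^0(P_j+Q)+\sum_{k\leq2}\Psi_\de^{1-k}D_0^k.
\]
In the first term we commute $\chi$ to the right, which produces $(\Psi_\de^{-1}D_0+\Psi_\de^0)Z$. The lemma now follows from \eqref{eq: H minus one} and $\|Zu\|\leq CE^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: main}]
\ 

\noindent\textbf{Step 1:} \emph{Two energy inequalities.}
By the usual integration by parts, \eqref{eq: energy} remains true with $P_j+Q$ in place of $P_j$, if we change the density and the flux by $O(\de)\mathrm e_j$ and allow an error $O(\de)\mathrm e_j$. The new flux is still at least $\frac12\mathrm e_j$ in the outward direction for $|y|\geq2$.

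We integrate the identity for $u$ against a positive even weight which is constant for $|y|\leq2$, is non-increasing in $|y|$, and has non-zero derivative for $3\leq|y|\leq10$. This gives a quantity $\tilde E$, comparable to $E$, with
\begin{equation}\label{eq: step one}
 \tilde E'+C^{-1}\int_{|y|\geq3}\mathrm e_j[u]\leq C\de E+C\big(\|S\|+\|u\|+\|D_1u\|\big)E^{1/2}.
\end{equation}
Next we integrate the identity for $Zu$, with index $j+1\geq1$, against $\chi^2$. The flux term has a favorable sign. By Lemma \ref{le: commutator} and \eqref{eq: Z commutators}, there is $\tilde E_Z$, comparable to $E_Z$, with
\begin{equation}\label{eq: step one Z}
 \tilde E_Z'+2E_Z\leq C\de(E+E_Z)+C\big(\|S\|_Z+\|u\|_Z+\|D_1u\|_Z\big)E_Z^{1/2}.
\end{equation}
For $j\geq2$ the form $2j\,x_0^2+(2j+2)x_1^2-8x_0x_1$ is positive definite. The term containing $\mathbf s$ in \eqref{eq: energy} can then be absorbed, leaving a positive multiple of $\mathrm e_j$ on the left. This proves the proposition for $j\geq2$, with $\E_j=\tilde E+\tilde E_Z$.

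\noindent\textbf{Step 2:} \emph{The energy near the trapped set.}
We recover the energy in $\{|y|\leq3\}$ by integrating along $Z$. Choose $\phi\in C_c^\infty((-4,4))$ with $\phi'=1$ on $[-3,3]$. Write $\phi Z_0=Y+Y'$, with $Y\in\Psi_\de^0$ self-adjoint and $Y'\in\Psi_\de^{-1}$. The operators $Yy\d_y$ and $i\phi Z_1$ have imaginary principal symbols, so their symmetric parts lie in $\Psi_\de^0$. For any $v$ this gives
\[
 -2\Re(\phi Zv,v)=\int\phi'|v|^2+\frac{\md}{\md t}(Yv,v)+O(\de)\big(\|v\|^2+\|D_0v\|_{H^{-1}}^2\big).
\]
We apply this to $v=Du,\ D_1u,\ \Omega_iu,\ u$. For these, \eqref{eq: Z commutators} yields $\|\chi Zv\|\leq CE_Z^{1/2}+C\de E^{1/2}$. Summing and using \eqref{eq: H minus one}, we find a function $\mathcal R(t)=O(\de)E$ such that
\begin{equation}\label{eq: step two}
 \mathcal R'+\tfrac12E\leq C\int_{|y|\geq3}\mathrm e_j[u]+CE_Z+C\|S\|^2.
\end{equation}

\noindent\textbf{Step 3:} \emph{Conclusion.}
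Put $\E_j=\mathcal R+\Gamma(\tilde E+\tilde E_Z)$. For $\Gamma$ large, the left hand sides of \eqref{eq: step one} and \eqref{eq: step one Z} absorb the first two terms on the right of \eqref{eq: step two}. Taking $\de$ small and applying the Cauchy-Schwarz inequality gives \eqref{eq: main}.
\end{proof}

\section{The non-linear evolution}\label{sec: nonlinear}

We next show that a solution is attracted by the family $g_\beta$ for as long as the growing mode is small. Fix $s\geq d+8$ as in Theorem \ref{thm: high}.

\begin{thm}\label{thm: attraction}
There are $\alpha,C>0$, and for every sufficiently small $\de>0$ there is $\e_1>0$, with the following property. Let $|\beta_0|\leq\e_1$, and consider smooth vacuum data on $U\cap\{t=0\}$ whose $C^{s+2}$ distance from the data of $g_{\beta_0}$ is $\e\leq\e_1$. Then there are $\tx\in(0,\infty]$, a smooth curve $\beta(t)=(A(t),B(t),J(t))$ with $\beta(0)=\beta_0$, and a smooth vacuum metric $g$ on $U\cap\{t\leq\tx\}$ with these data, such that
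\begin{equation}\label{eq: attraction}
 \|(g-g_{\beta(t)})(t)\|_s+e^t|A'(t)|+|B'(t)|+|J'(t)|\leq C\e e^{-\alpha t}.
\end{equation}
The exit time $\tx$ is the first time at which $e^t|A(t)|=\de$. On compact time intervals, $g$ and $\beta$ depend continuously on the data and on $\beta_0$. The exit time is lower semicontinuous, and the two conditions
\[
 \tx<\infty,\quad A(\tx)>0\qquad\text{and}\qquad \tx<\infty,\quad A(\tx)<0
\]
are open.
\end{thm}

We refer to these two cases as \emph{positive} and \emph{negative exit}.

\begin{proof}
\ 

\noindent\textbf{Step 1:} \emph{The gauge.}
Given a curve $\beta(t)$ and a one-form $\vartheta$, let $\hat g$ be obtained by inserting $\beta(t)$ in the components of $g_\beta$. Put $h=g-\hat g$ and
\[
 \Upsilon_l:=g^{ik}\big(\nabla_ih_{kl}-\tfrac12\nabla_lh_{ik}\big)-\vartheta_l.
\]
We solve the quasilinear wave equation
\begin{equation}\label{eq: reduced}
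 \Ric(g)-g-\D_g\Upsilon=0,
\end{equation}
where $\D_g$ is the symmetrized covariant derivative of $g$. At $t=0$ we take the lapse and shift of $g_{\beta_0}$ and determine their time derivatives by $\Upsilon=0$. Since $\beta'$ and $\vartheta$ will vanish near $t=0$, we have $\|h(0)\|_{s+1}\leq C\e$. The constraints and the Bianchi identity imply, as usual, that $\Upsilon=0$ and $\Ric(g)=g$ throughout. The sides of $U$ are spacelike for all metrics near $g_N$, so there are no boundary conditions.

We choose $\beta$ and $\vartheta$ successively on the intervals $[t_n,t_{n+1}]$, where $t_n=nL$ and $L\geq1$ is fixed in Step 3. Let $\kappa(t)$ be smooth, equal to $0$ for $t\leq\frac14$ and to $1$ for $t\geq\frac34$. For $v\in\Q_0$ define, using Lemma \ref{le: Birkhoff},
\[
 k(v):=\kappa\,\dot g_{\dot\beta(v)}+\D\big(\kappa w(v)\big),\qquad \vartheta(v):=-\G k(v).
\]
Then $k(v)=v$ for $t\geq\frac34$, so $\vartheta(v)$ is supported in $\{\frac14\leq t\leq\frac34\}$. Fix a linear projection $\pi:\Q\to\Q_0$.

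Suppose that the solution has been constructed up to $t_n$. To describe the next interval we translate $t_n$ to $0$, which multiplies $A$ by $e^{t_n}$. Let $h_n$ be the solution of $Ph_n=0$ with the same Cauchy data as $h$ at this time, and set
\begin{equation}\label{eq: feedback}
 v_n:=\pi\Pi h_n,\qquad \beta(t):=\beta(0)+\kappa(t)\dot\beta(v_n),\qquad \vartheta:=\vartheta(v_n)
\end{equation}
for $0\leq t\leq L$. With $\mathrm h_n:=\|h(t_n)\|_s$, we have $|v_n|\leq C\mathrm h_n$.

We argue by continuity, and work on a time interval on which
\begin{equation}\label{eq: bootstrap}
 \|h(t)\|_s+e^t|A(t)|+|B(t)|+|J(t)|\leq3\de.
\end{equation}
After division by $\frac12g^{-1}(\md t,\md t)$, equation \eqref{eq: reduced} has the form \eqref{eq: quasilinear}. By Lemma \ref{le: family} and \eqref{eq: linearized}, the hypotheses of Theorem \ref{thm: high} hold with $C\de$ in place of $\de$. Since each $g_\beta$ is a vacuum metric, $f$ is supported in the intervals $[t_n,t_n+1]$, where $|f|\leq C|v_n|$. Constants denoted by $C$ are independent of $L$ and $\de$.

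\noindent\textbf{Step 2:} \emph{The low frequencies.}
We again translate $t_n$ to $0$. The linearization of \eqref{eq: reduced} in $(h,v_n)$, at $h=0$, $v_n=0$ and $\beta(0)=0$, says that the operator \eqref{eq: linearized} applied to $h+\kappa\dot g_{\dot\beta(v_n)}$ equals $\D(\G h-\vartheta(v_n))$. This is solved by
\[
 h^{\mathrm{lin}}:=h_n-k(v_n),
\]
because $k(v_n)-\kappa\dot g_{\dot\beta(v_n)}$ is pure gauge. The standard energy estimate for \eqref{eq: quasilinear} gives $\|h\|_s\leq C_L\mathrm h_n$ on $[0,L]$. The terms discarded in the linearization are therefore $O(C_L\de\mathrm h_n)$ in $H^{s-1}$, and so
\begin{equation}\label{eq: linear error}
 \|h-h^{\mathrm{lin}}\|_{s-1}\leq C_L\de\,\mathrm h_n\qquad\text{on }[0,L].
\end{equation}

Near $t=0$ we have $\Upsilon=\vartheta=0$, so the Cauchy data of $\G h$ are $O(\de\mathrm h_n)$ in the norm $\|\cdot\|_{s-1}$. Also $D_0^2(h-h_n)=O(\de\mathrm h_n)$ in $H^{s-1}$ at $t=0$, by the two equations. Hence $\|\G h_n(0)\|_{s-1}\leq C\de\mathrm h_n$. Proposition \ref{prop: expansion} gives $|\G\Pi h_n|=|\Pi\G h_n|\leq C\de\mathrm h_n$, and since $\Q$ is finite-dimensional,
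\begin{equation}\label{eq: projection error}
 |\Pi h_n-v_n|\leq C\de\,\mathrm h_n.
\end{equation}
For $t\geq1$ we have $h^{\mathrm{lin}}=(h_n-\Pi h_n)+(\Pi h_n-v_n)$. We combine Proposition \ref{prop: expansion} with \eqref{eq: linear error} and \eqref{eq: projection error}. If $\de$ is small in terms of $L$, the result, in the original time variable, is
\begin{equation}\label{eq: low}
 \|h(t)\|_0\leq Ce^{-(t-t_n)/2}\,\mathrm h_n,\qquad t_n\leq t\leq t_{n+1}.
\end{equation}

\noindent\textbf{Step 3:} \emph{Closing the estimates.}
Inserting \eqref{eq: low} in Theorem \ref{thm: high} and using $4\alpha\leq\frac12$, we obtain
\[
 e^{4\alpha t}\|h(t)\|_s^2\leq C_1\e^2+C_1\sum_{t_n<t}e^{4\alpha t_n}\mathrm h_n^2,
\]
with $C_1$ independent of $L$. By induction, the right hand side is at most $C_1\e^2(1+C_1)^{1+t/L}$. We fix $L$ such that $1+C_1\leq e^{2\alpha L}$. Then $\|h(t)\|_s\leq C\e e^{-\alpha t}$, and \eqref{eq: feedback} gives the rest of \eqref{eq: attraction}.

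For $\e_1$ small in terms of $\de$, this improves \eqref{eq: bootstrap} as long as $e^t|A|\leq2\de$. The solution therefore exists until that bound is reached, which is strictly later than $\tx$ if $\tx<\infty$. On a compact time interval the construction consists of finitely many well-posed problems and bounded linear maps, which gives the continuous dependence. The assertions about the exit follow, because $(e^t|A|)'\geq\de-C\e>0$ at $\tx$.
\end{proof}

If $\tx=\infty$, then $A(t)\to0$, and \eqref{eq: attraction} shows that $B(t)$ and $J(t)$ have limits $B$ and $J$. Integrating \eqref{eq: attraction} from infinity and using Sobolev embedding, the equation and \eqref{eq: feedback}, we get
\begin{equation}\label{eq: convergence}
 g-g_{(0,B,J)}=O(\e e^{-\alpha t})\ \text{ in }C^d,\qquad |B-B(0)|+|J-J(0)|\leq C\e.
\end{equation}

To first order, the parameters are given by the linearized solution.

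\begin{lemma}\label{le: first order}
Let $\beta_0=0$. Suppose that the data differ from those of $g_N$ by $\lambda$ times the data of a linearized solution $\dot h$, up to $o(\lambda)$ in $C^{s+2}$, and that
\[
 \Phi[\dot h]=\dot Ae^t+\dot By+\dot C(1-y^2)e^{-t}.
\]
Then $(A(t),B(t))=\lambda(\dot A,\dot B)+o(\lambda)$ as $\lambda\downarrow0$, uniformly for $1\leq t\leq\tx$ and for bounded sets of linearized data. In particular, if $\dot A\neq0$ and $\lambda$ is small, the solution exits with the sign of $\dot A$.
\end{lemma}

\begin{proof}
Since $\Phi[\dot h]$ is gauge invariant, we may take $\dot h$ in the gauge used above, so that $P\dot h=0$ and $\G\dot h=0$. Then $v_0=\lambda\Pi\dot h+o(\lambda)$. By \eqref{eq: g dot}, the first two components of $\dot\beta(v_0)$ are $\lambda(\dot A,\dot B)+o(\lambda)$.

On any fixed time interval the left hand side of \eqref{eq: bootstrap} is $O(\lambda)$. Hence \eqref{eq: linear error} and \eqref{eq: projection error} hold there with right hand sides $O(\lambda^2)$. As $\Pi$ commutes with time translations, this gives $v_n=O(\lambda^2)$ for each fixed $n\geq1$. By \eqref{eq: attraction}, the parameters change by at most $C\lambda e^{-\alpha t_n}$ after time $t_n$. Now let first $\lambda\to0$ and then $n\to\infty$. The last assertion follows since $A(t)\to0$ when $\tx=\infty$.
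\end{proof}

\section{The final states}\label{sec: final}

It remains to follow the solution after the exit, and to match observers with copies of $U$. We use the following local stability theorem for de Sitter space, which is the vacuum case of Ringstr\"om's result \cite[Theorem 2]{R08}; see \cite{Fr86} for the original global theorem. \emph{There is $R>0$ such that, if smooth vacuum data on the Euclidean ball of radius $R$ are sufficiently close in $C^4$ to $(\gamma_{\mathrm{eucl}},\gamma_{\mathrm{eucl}}/\sqrt3)$, then every future inextendible causal curve starting in the concentric ball of radius $R/4$ is of type \ref{it: dS}.}

\begin{lemma}[After the exit]\label{le: exit}
Let $\de$ be small, and let $\e_1$ be small in terms of $\de$. Suppose that $\tx<\infty$ in Theorem \ref{thm: attraction}. Then every observer meeting $\{t=\tx,\ |y|\leq2\}$ is of type \ref{it: dS} if the exit is positive, and of type \ref{it: BH} if it is negative.
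\end{lemma}

\begin{proof}
Translate $\tx$ to $0$. By \eqref{eq: attraction}, the data on this slice are $O(\e_1)$-close in $H^{s+1}\times H^s$ to those of
\[
 g_{(\pm\de,0,0)}=-\frac{\md r^2}{\nu}+\frac{\nu}{\de^2}\,\md x^2+r^2g_{S^2},\qquad \nu(r)=\frac{(r-1)^2(r+2)}{3r}.
\]
Here $r$ starts at $1\pm\de+O(\de^2)$. It increases to $\infty$ for the upper sign and decreases to $0$ for the lower one. Along a future causal curve of this model, $x$ changes by at most $\de\int\nu^{-1}|\md r|$, which tends to $1$ as $\de\to0$. We fix $\de$ so that this is less than $\frac32$. By Cauchy stability, $g$ is then as close as we like to the model in the part of $\{|x|\leq8\}$ where $r$ stays in any given compact subset of $(0,\infty)$. In this part the observer has $|x|\leq4$.

Consider the upper sign. As $r\to\infty$, the slices of constant $r$ converge locally and uniformly to Euclidean space, and their principal curvatures $(\sqrt\nu)'$ and $\sqrt\nu/r$ tend to $1/\sqrt3$. We fix one large value of $r$ and apply Ringstr\"om's theorem to the ball centered at the observer.

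Consider the lower sign. The observer meets the slab $\mathcal K=\{r=\frac12,\ |x|\leq5\}$, whose spheres are trapped. It suffices to bound the Lorentzian distance from $\mathcal K$ to any point in its future, which we do by Hawking's focusing argument \cite{HE73}. By global hyperbolicity, a positive distance is attained by a timelike geodesic. This geodesic is normal either to $\mathcal K$ or to one of its two boundary spheres, and has no focal point of that submanifold before its endpoint.

We compute the expansion $\Theta$ of these congruences in the model. For the geodesics normal to $\mathcal K$, the volume density is $r^2\sqrt\nu$ and $\dot r=-\sqrt\nu$. The geodesics normal to a boundary sphere satisfy $\dot r=-\sqrt{p^2+\nu}$ with a constant $p\in\R$, and their volume density is proportional to
\[
 r^2\sqrt{p^2+\nu(r)}\int_r^{1/2}\big(p^2+\nu(r')\big)^{-3/2}\md r'.
\]
On $(0,1)$ the function $\nu$ is decreasing, and $\frac{\nu'}{2\nu}\geq-\frac1{2r}-\frac1{1-r}$. In both cases we therefore have
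\[
 \frac{\Theta}{\dot r}\geq\frac2r-\frac1{2r}-\frac1{1-r}-\frac1{\frac12-r},
\]
and the right hand side exceeds $11$ at $r=\frac1{10}$.

The ratio $\Theta/\dot r$ is the logarithmic derivative, with respect to $r$, of the Jacobian of the normal exponential map, multiplied in the second case by the affine parameter. It thus extends continuously to the null normal directions $p=\pm\infty$, where the Jacobian is also non-zero. By compactness, $\Theta/\dot r\geq10$ at $r=\frac1{10}$ for the metric $g$ as well. Since $\nu(\frac1{10})>5$, each of our geodesics reaches $r=\frac1{10}$ after bounded proper time with $\Theta\leq-3$. The Raychaudhuri inequality $\dot\Theta\leq1-\frac13\Theta^2$ then produces a focal point within a further time $\frac32$.
\end{proof}

We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm: final}]
By Cauchy stability and finite speed of propagation, $M$ contains a region $\{0\leq T\leq5\}$ on which $g-g_N=O(\e)$ in $C^{s+3}$, provided $N$ is large. For each $X_0\in\R$, the slice $\{t=0,\ |y|\leq10\}$ of \eqref{eq: patch} lies in this region, because $\sinh T=y^2/2$ on it. We apply Theorem \ref{thm: attraction} to the induced data, with $\beta_0=0$. The resulting solution embeds in $M$ as a part $U(X_0)$ of the domain of dependence of the slice. The embedding depends continuously on $X_0$ on compact time intervals.

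Fix an observer. For $y_0\in[-3,3]$, it meets $\{\sinh T=y_0^2/2\}$ exactly once. Hence there is a continuous function $X_0(y_0)$ such that the observer enters $U(X_0(y_0))$ at $t=0$, $y=y_0$. Let $I_\pm$ be the set of $y_0$ for which it satisfies $\pm y>2$ in this region at some time $t<\tx$. These sets are open, and $\pm3\in I_\pm$. They are disjoint, because $|y|$ increases along causal curves in $\{|y|\geq2\}$, and a causal curve cannot re-enter a domain of dependence.

Some $y_0$ therefore belongs to neither set. In the corresponding region the observer stays in $\{|y|\leq2\}$ until $\tx$. If $\tx=\infty$, it is of type \ref{it: KdS} by \eqref{eq: convergence}. Otherwise Lemma \ref{le: exit} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: uniform}]
For $x_0\in[-1,1]$, we center $U$ at $x=x_0$ and apply Theorem \ref{thm: attraction} with $\beta_0=(B_0x_0,B_0,J_0)$, the parameter of the translated metric. Then $|A(t)-B_0x_0|\leq C\e\leq\frac12|B_0|$. The solutions with $x_0=1$ and $x_0=-1$ thus exit with opposite signs. Since both kinds of exit are open conditions, $\tx=\infty$ for some $x_0$. The theorem follows from \eqref{eq: convergence}.
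\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: criterion}]
Let $\dot h$ be a linearized solution with data $(\dot\gamma,\dot K)$. Then $\varphi=(1+\d_T)\Phi[\dot h]$ at $T=0$, so Lemma \ref{le: Birkhoff} gives
\begin{equation}\label{eq: dilaton}
 \Phi[\dot h]=\varphi_0\sinh T+(\varphi_1\cos X+\varphi_2\sin X)\cosh T.
\end{equation}
In the coordinates \eqref{eq: patch} this has $\dot A=\frac12\varphi(X_0)$ and $\dot B=\varphi'(X_0)$. We apply Lemma \ref{le: first order} to all the regions $U(X_0)$.

If $\varphi$ has no zeros, they all exit with the sign of $\varphi$, and the proof of Theorem \ref{thm: final} gives the first two assertions. If $\varphi$ changes sign, both kinds of exit occur, and hence $\tx=\infty$ for some $X_0$. The curves $\{y=0,\ \omega=\mathrm{const}\}$ in these regions extend to observers of all three types. Whenever $\tx=\infty$ we have $\varphi(X_0)=o(1)$ and $B=\lambda\varphi'(X_0)+o(\lambda)$. It remains to note that $(\varphi')^2=\varphi_1^2+\varphi_2^2-(\varphi-\varphi_0)^2$.
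\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: fragmentation}]
We construct the data on a late slice $\Sigma=\{T=T_1\}\cong(\R/2\pi\mathbb Z)\times S^2$. By Cauchy stability towards the past, this suffices. We use the variables $(\gamma,\varpi)$, where $\varpi=\sqrt{\det\gamma}\,(K-(\tr K)\gamma)^\sharp$. Let $T_1$ be so large that the domains of dependence of the arcs $|X|<\frac\pi{3n}$ and $|X-\frac\pi n|<\frac\pi{3n}$ contain open arcs of future infinity.

\noindent\textbf{Step 1:} \emph{A wave packet.}
Let $Y$ be the zonal spherical harmonic with $\ell=2$, and let $\mathsf w$ be the vector field dual to ${*}\md Y$. Take $0\neq\phi\in C_c^\infty((\frac\pi{3n},\frac{2\pi}{3n}))$, and set
\[
 \gamma_1=\phi(X)\,\md X\cdot\mathsf w^\flat,\qquad
 \varpi_1=\sqrt{\det\gamma}\,\big(\phi'(X)\,\d_X\cdot\mathsf w+\tilde\phi(X)(\mathcal L_{\mathsf w}g_{S^2})^\sharp\big),
\]
with $\gamma$ the background metric. By parity, the linearized Hamiltonian constraint and the $X$ component of the linearized momentum constraint hold. The remaining component is a multiple of $\mathsf w$. Since $\operatorname{div}\mathcal L_{\mathsf w}g_{S^2}=-4\mathsf w^\flat$, it can be solved algebraically for $\tilde\phi$, which is then supported in $\operatorname{supp}\phi$. Note that
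\begin{equation}\label{eq: momentum}
 \int\varpi_1^{ik}\d_X(\gamma_1)_{ik}\neq0.
\end{equation}

Let $\mathsf G$ be the finite group generated by $X\mapsto-X$, by $X\mapsto X+\frac{2\pi}n$, and by the rotations through $\pi$ about the three axes of $S^2$. Adding the $2n$ disjoint images of the packet gives $\mathsf G$-invariant linearized data $\mathsf d_1$. They vanish on $2n$ gaps, centered at the multiples of $\frac\pi n$.

\noindent\textbf{Step 2:} \emph{Exact data.}
On a closed hypersurface, the linearized constraint map has closed range, and its cokernel is the space of Killing fields of the spacetime \cite{Mo75,FMM80}. No non-zero element of $\mathfrak{so}(2,1)\oplus\mathfrak{so}(3)$ is $\mathsf G$-invariant. By the implicit function theorem, as in \cite{FMM80}, the $\mathsf G$-invariant solutions of the constraints thus form a manifold near the Nariai data $\mathsf d_0$, whose tangent space consists of the invariant linearized solutions. Hence there is a curve of smooth invariant solutions
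\[
 \mathsf d_0+\varsigma\mathsf d_1+\varsigma^2\mathsf d_2+O(\varsigma^3),
\]
and we may add any invariant linearized solution to $\mathsf d_2$. On each gap, $\mathsf d_2=(\gamma_2,\varpi_2)$ solves the linearized constraints. It therefore defines a function $\Phi$ of the form \eqref{eq: dilaton}, and a trigonometric polynomial $\varphi$, both depending on the gap.

\noindent\textbf{Step 3:} \emph{Adjacent gaps differ.}
The momentum constraint implies
\[
 \frac{\md}{\md X}\int_{S^2}\varpi^{Xk}\gamma_{kX}=\frac12\int_{S^2}\varpi^{ik}\d_X\gamma_{ik}.
\]
The background momentum has only $S^2$ components, equal to $-\sinh T_1$ times the densitized dual metric of $S^2$. We integrate the terms of order $\varsigma^2$ across one packet. The result is that the quantity
\[
 -8\pi\big(\cosh T\,\d_T\Phi-\sinh T\,\Phi\big)=-8\pi\varphi_0
\]
jumps by half the integral \eqref{eq: momentum}. So the polynomials $\varphi^{(1)},\varphi^{(2)}$ of two adjacent gaps are different. Consequently there are $X_1,X_2$, in the corresponding arcs of future infinity, with $\varphi^{(1)}(X_1)\neq\varphi^{(2)}(X_2)$.

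For homogeneous data, the only linearized constraint is $\tanh T\,\d_T\Phi=\Phi$. There is thus an invariant linearized solution with $\Phi=\sinh T$. Adding a multiple of it to $\mathsf d_2$ shifts both polynomials by the same constant, so we can arrange that $\varphi^{(1)}(X_1)$ and $\varphi^{(2)}(X_2)$ have opposite signs.

Finally, take the coordinates \eqref{eq: patch} centered at $X_1$ and at $X_2$. Translate $t$ by so large an amount that the two copies of $U$ lie in the domains of dependence of the gaps. There the perturbation is of order $\varsigma^2$, so Lemma \ref{le: first order} applies with $\lambda=\varsigma^2$. For small $\varsigma$, the two regions exit with opposite signs. By Lemma \ref{le: exit}, their spheres $\{t=\tx,\ y=0\}$ and the translates of these under $\mathsf G$ have the required properties.
\end{proof}

\end{document}
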